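\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb,amsthm}
\usepackage[leqno]{amsmath}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\pa{\partial}
\def\les{\lesssim}
\def\xR{\mathbf R}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cD{\mathcal D}
\def\cB{\mathcal B}
\def\lo{^{\flat}}
\def\hi{^{\sharp}}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{A Cauchy theory for the 2D gravity-capillary waves\\
down to the bounded velocity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

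\begin{abstract}
We show that the 2D gravity-capillary water waves system, over an arbitrary
bottom and for data of any size, is locally well-posed in
$H^{s+\frac12}(\xR)\times H^s(\xR)$ for every $s>\frac32$, with unconditional
uniqueness. The earlier thresholds were $s>\frac94$ for general bottoms
(Nguyen \cite{Ng}) and $s>2$ in deep water (Wan \cite{Wan}). The proof combines
a normal form in arclength variables with a semi-classical Strichartz estimate
for a transport field which is far from Lipschitz.
\end{abstract}

\section{Introduction}
\subsection{The equations}
Fix a connected open set $\mathcal O\subset\xR^2$. Its boundary, the bottom, may
be rough or empty. We say that a function $\eta$ \emph{has depth} $h>0$ if
\[
\{(x,y): y>\eta(x)-h\}\subset\mathcal O .
\]
This is the usual strip condition, once the region above the surface has been
added to the container. The fluid fills $\Omega=\mathcal O\cap\{y<\eta(x)\}$ and
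its free surface is $\Sigma=\{y=\eta(x)\}$. The velocity potential $\phi$
minimizes $\int_\Omega|\nabla\phi|^2$ among functions with a given trace $\psi$
on $\Sigma$, and $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_\Sigma$. With gravity $g>0$
and unit surface tension, the motion is governed by
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\pa_t\eta=G(\eta)\psi,\\
&\pa_t\psi=\kappa-g\eta-\frac12\psi_x^2
+\frac12\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{1+\eta_x^2},
\end{aligned}
\right.
\qquad \kappa=\pa_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big).
\end{equation}
We abbreviate this to $\pa_t(\eta,\psi)=\mathcal X(\eta,\psi)$. The velocity on
$\Sigma$ is $(V,B)$, where
\[
B=\frac{\eta_x\psi_x+G(\eta)\psi}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x .
\]
We put $\cH^s=H^{s+\frac12}(\xR)\times H^s(\xR)$, and call a solution
\emph{smooth} if it is continuous with values in every $\cH^s$.

\subsection{The problem}
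We look for small values of $s$ for which \eqref{ww} is well-posed in $\cH^s$.
The capillary scaling is critical at $s=1$. Alazard, Burq and Zuily \cite{ABZ1}
solved the problem for $s>\frac52$, where the velocity is Lipschitz, and they
proved Strichartz estimates in \cite{ABZ2}. De Poyferr\'e and Nguyen
\cite{PN1,PN2} used dispersion to reach $s>\frac52-\frac3{20}$, and asked whether
$s>2$ is enough. Nguyen \cite{Ng} obtained $s>\frac94$, with uniqueness in a
Strichartz class. Ai \cite{Ai} later improved the results in higher dimensions.
All these works allow general bottoms, and in all of them the velocity is
Lipschitz at almost every time.

In infinite depth, Wan \cite{Wan} went below this barrier by means of cubic
modified energies, building on \cite{IT,AIT}. In the present normalization his
threshold is $s>2$, where the curvature is bounded. He assumes that a low
H\"older norm of the data is small, and his solutions are unique as limits of
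regular ones. To our knowledge this is the lowest threshold in the literature.
The next natural level is the one at which the velocity is merely bounded and the
curvature is square integrable.

\medskip\noindent
{\bf Q:} {\it Is \eqref{ww} well-posed in $\cH^s$ for all $s>\frac32$?}

\medskip
We prove that it is, for large data and general bottoms. The proof has three
parts.

In Section \ref{s:red} we parametrize $\Sigma$ by arclength, as in \cite{AmMa}
and in the paracomposition of \cite{ABZ2,Ng}, so that the dispersive term becomes
$|D|^{3/2}$. We use a version of Alinhac's good unknown \cite{Ali,AM} which is
insensitive to rotations and to Galilean boosts. The cubic terms are then
balanced in the sense of Ai, Ifrim and Tataru \cite{AIT}: they are controlled by
the $C^{3/4+}$ norm of the slope and the $C^{1/4+}$ norm of the velocity, where
\cite{Wan} needs $C^{1+}$ and $C^{1/2+}$. The elliptic analysis uses an almost
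holomorphic extension, in the sense of H\"ormander and Dyn'kin, to a thin strip.
It therefore does not see the bottom.

In Section \ref{s:str} we prove a Strichartz estimate with the semi-classical gain
of almost $\frac14$ derivative. The transport field is the sum of a Lipschitz
function and of waves which travel more slowly than the frequency under study.
The waves are absorbed in a phase. This is related to the gauge transforms of
\cite{Tao,AL} and to the integration along the Hamilton flow in \cite{Ai2}. We
then count wave packets, in the manner of Smith and Tataru \cite{ST}. The remaining
quadratic terms are removed by a normal form \cite{Sh,IT,Wan}, applied twice.

In Section \ref{s:proof} we apply the resulting linear estimate both to \eqref{ww}
and to its linearization. Uniqueness comes from the argument used for Lipschitz
semigroups of conservation laws \cite{Br}.

\subsection{Main results}
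The first two results concern smooth solutions on $[0,T]$ such that
\begin{equation}\label{hyp}
\nm{(\eta,\psi)(t)}_{\cH^{s_0}}\le M\quad\text{and}\quad
\eta(t)\text{ has depth }h,\qquad 0\le t\le T .
\end{equation}

\begin{theo}\label{t:apriori}
Let $s_0>\frac32$ and $M,h>0$. There is $T_0>0$ such that every smooth solution
satisfying \eqref{hyp} with $T\le T_0$ obeys
\[
\nm{\eta_x}_{L^2([0,T];C^{3/4})}+\nm{(V,B)}_{L^2([0,T];C^{1/4})}\le C
\]
and, for every $s\ge s_0$,
\[
\nm{(\eta,\psi)}_{L^\infty([0,T];\cH^s)}\le C_s\nm{(\eta,\psi)(0)}_{\cH^s}.
\]
Here $T_0$ and $C$ depend only on $s_0,M,h,g$, and $C_s$ depends also on $s$.
\end{theo}

\begin{theo}\label{t:lin}
Under the same assumptions, every smooth solution of
\begin{equation}\label{lin}
\pa_t(\dot\eta,\dot\psi)=d\mathcal X(\eta,\psi)(\dot\eta,\dot\psi)+(f_1,f_2)
\end{equation}
satisfies
\[
\nm{(\dot\eta,\dot\psi)}_{L^\infty([0,T];\cH^{-1/4})}\le
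C\nm{(\dot\eta,\dot\psi)(0)}_{\cH^{-1/4}}+C\nm{(f_1,f_2)}_{L^1([0,T];\cH^{-1/4})}.
\]
\end{theo}

These estimates lead to the answer to {\bf Q}. Let $\mathcal U^s(R,h)$ be the
convex set of data which have depth $h$ and $\cH^s$ norm at most $R$.

\begin{theo}\label{t:Cauchy}
Let $s>\frac32$ and $R,h>0$. There is $T>0$ with the following properties.
\begin{enumerate}
\item Each datum in $\mathcal U^s(R,h)$ gives rise to a solution
$(\eta,\psi)\in C^0([0,T];\cH^s)$ of \eqref{ww} with depth $h/2$.
\item There is no other solution in $L^\infty([0,T];\cH^s)$ with this datum and
with depth bounded from below.
\item The solution map is continuous from $\mathcal U^s(R,h)$ to
$C^0([0,T];\cH^s)$, and it is Lipschitz for the $\cH^{-1/4}$ distance.
\end{enumerate}
\end{theo}

\begin{rema}
Theorem \ref{t:Cauchy} lowers the threshold of \cite{Ng} by $\frac34$ of a
derivative, and that of \cite{Wan} on the line by $\frac12$. We do not treat the
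periodic problem, which \cite{Wan} also covers. The bounds $(V,B)\in L^\infty$ and
$\kappa\in L^2$ are used throughout, but we do not claim that $\frac32$ is optimal.
\end{rema}

The results quoted without proof are stated in the Appendix as (A1)--(A4).

\section{Preliminaries on arclength and dyadic analysis}
It suffices to prove Theorems \ref{t:apriori} and \ref{t:lin} for
$s_0=\frac32+2\delta$ with $0<\delta<\frac18$. Until Section \ref{ss:Cauchy},
$(\eta,\psi)$ is a smooth solution satisfying \eqref{hyp} with $T\le1$. We fix
$\sigma=s-\frac12\ge1+2\delta$ and set
\[
\gamma=\frac34+\delta,\qquad \beta=\frac14+\frac\delta{16},\qquad
\frac1q=\frac12-\frac\delta8,\qquad \frac1p=1-\delta .
\]
Constants in $\les$ and $\approx$ may depend on $\delta,\sigma,M,h,g$. We write
$\nm\cdot_r$ for the spatial $L^r$ norm.

\subsection{Arclength variables}
We identify $\xR^2$ with $\mathbf C$, so that $z_1\cdot z_2=\RE(z_1\bar z_2)$.
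Functions on $\Sigma$ are regarded as functions of
\[
\alpha=x+\int_{-\infty}^x\big(\sqrt{1+\eta_x^2}-1\big)\,dx' .
\]
Put $\pa=\pa_\alpha$, $D=-i\pa$, $\Lambda=|D|^{3/2}$ and
\[
z=x+i\eta,\qquad \tau=\pa z=e^{i\theta},\qquad n=i\tau,\qquad v=V+iB,\qquad
b=\alpha_t+V\alpha_x .
\]
Then $\kappa=\pa\theta$, $\cos\theta\gtrsim1$, and the material derivative is
$D_t=\pa_t+b\pa$.

The change of variables is bi-Lipschitz. It thus preserves $H^r$ for $0\le r\le1$,
and also $H^{-1/4}$ by duality, since its Jacobian is a multiplier of $H^{1/4}$.
As $\pa=\cos\theta\,\pa_x$ and $\theta,\pa\psi$ are bounded, Moser's inequalities give
\begin{equation}\label{equiv}
\nm\theta_{H^\sigma}+\nm\psi_{H^{\sigma+1/2}}+\nm\eta_2\approx\nm{(\eta,\psi)}_{\cH^s},
\qquad \nm{\tau-1}_{H^\sigma}\les\nm\theta_{H^\sigma},
\end{equation}
where the $\cH^s$ norm is taken in $x$ and the others in $\alpha$. By (A2),
$\nm v_{H^{1/2+2\delta}}\les1$. Moreover $\nm b_\infty\les1$, because
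$\alpha_t=\eta_t\sin\theta-\int_{-\infty}^x\eta_t\,\pa_x\sin\theta$.

System \eqref{ww} and the identity $|\tau|=1$ give
\begin{equation}\label{eqs}
\begin{gathered}
D_tz=v,\qquad D_t\psi=\kappa-g\eta+\tfrac12|v|^2,\qquad \pa\psi=v\cdot\tau,\\
D_t\tau=\pa v-\tau\pa b,\qquad \pa b=\tau\cdot\pa v .
\end{gathered}
\end{equation}
Differentiating the second equation yields $\tau\cdot D_tv=\pa\kappa-g\sin\theta$.
Since $\pa^2n=-\tau\pa\kappa-\kappa^2n$, it follows that
\begin{equation}\label{euler}
D_tv+ig+\pa^2n=an,\qquad a=n\cdot D_tv+g\cos\theta-\kappa^2 .
\end{equation}

Consider now \eqref{lin} and put $r=\dot\psi-B\dot\eta$. By (A3), as in \cite{La},
\[
\pa_t\dot\eta+\pa_x(V\dot\eta)=G(\eta)r+f_1,\qquad
D_tr+(g+D_tB)\dot\eta=\pa_x(\cos^3\theta\,\pa_x\dot\eta)+f_2-Bf_1 .
\]
Let $w=\dot\eta\cos\theta$ and $\cN=\cos\theta\,G(\eta)$. We have
$w\,d\alpha=\dot\eta\,dx$ and
$\pa_x(\cos^3\theta\,\pa_x\dot\eta)=\pa^2w-\dot\eta\,\pa^2\cos\theta$. With the
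imaginary part of \eqref{euler}, the system becomes, in the variable $\alpha$,
\begin{equation}\label{wr}
\pa_tw+\pa(bw)=\cN r+f_1\cos\theta,\qquad D_tr=\pa^2w-aw+f_2-Bf_1 .
\end{equation}
The solution $(\eta_t,\psi_t)$ of the homogeneous system corresponds to
$w=n\cdot v$ and $r=r_0:=\kappa-g\eta-\frac12|v|^2$. For this solution the first
equation of \eqref{wr} reads $n\cdot D_tv-v\cdot Dv=\cN r_0$. Hence
\begin{equation}\label{a}
a=\cN r_0+v\cdot Dv+g\cos\theta-\kappa^2 .
\end{equation}

\subsection{Dyadic notation}
The letters $\la,\mu,\nu$ denote numbers in $\{1,2,4,\dots\}$. Let
$1=\sum P_\la$ be a Littlewood--Paley partition with even nonnegative symbols,
supported in $|\xi|\le2$ for $\la=1$ and in $\la/2\le|\xi|\le2\la$ otherwise. We
write $f_\la=P_\la f$, unless $f_\la$ is given its own definition. Let $P^\pm$ be
the projections on $\pm\xi>0$, $P_\la^+=P_\la P^+$, and
$\mathsf H=-i\operatorname{sgn}D$, so that $|D|=\mathsf H\pa$.

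We fix a large absolute dyadic constant $K$. The notation $\mu\sim\la$, or
$|\xi|\sim\la$, means comparability up to an absolute factor much smaller than $K$.
Put $S_\la=P_{\le\max(1,\la/K)}$. When $\la$ is understood, we write
\[
f\lo=S_\la f,\qquad f\hi=f-f\lo,\qquad \cD_\la=\pa_t+b\lo\pa,\qquad
L_\la=\cD_\la+\tfrac12(\pa b\lo)+i\Lambda .
\]
For $\la\ge K$, $P_\la$ annihilates any product of at most four factors of type
$\flat$. This includes $z\lo$, since $z-\alpha$ is bounded.

The solution is measured at each time by
\begin{gather*}
A=1+\nm\theta_{C^\gamma}+\nm v_{C^{\gamma-1/2}},\qquad
\eps_\la=\min(\la^{-\frac12-\delta},A\la^{-\gamma}),\\
e_\la=\nm{\theta_\la}_2+\nm{(\tau-1)_\la}_2+\la^{\frac12}\nm{\psi_\la}_2
+\la^{-\frac12}\nm{v_\la}_2,\qquad
c_\la=\sum_\nu\min\Big(\frac\nu\la,\frac{\nu^{\sigma+1}}{\la^{\sigma+1}}\Big)e_\nu .
\end{gather*}
Dyadic sums will be evaluated with the following facts. The sequences
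$\la^{\frac12+\delta}\eps_\la$ and $\la c_\la$ are nonincreasing. The sequences
$\la^\gamma\eps_\la\ge1$ and $\la^{\sigma+1}c_\la$ are nondecreasing. Finally,
\begin{equation}\label{sums}
c_\la\les\la^{-1-\delta},\qquad
\nm{\la^\sigma c_\la}_{\ell^2}\approx\nm{\la^\sigma e_\la}_{\ell^2},\qquad
\la^{\frac32}\eps_\la^2\le A^2\la^{-2\delta}.
\end{equation}

\begin{defi}
For $j=1,2$ we write $f=O_j(\la^m)$ if
\[
\nm f_\infty\les\la^m\eps_\la^j\quad\text{and}\quad
\nm f_2\les\la^m\eps_\la^{j-1}c_\la .
\]
We write $f=O_3(\la^m)$ if $\nm f_2\les A^2\la^{m-\frac32}c_\la$. A plain $O(\cdot)$
is a pointwise bound.
\end{defi}
For instance $\theta_\la,\tau_\la,\tau\hi=O_1(1)$ and
$v_\la,v\hi=O_1(\la^{1/2})$ for $\la\ge2$. By \eqref{sums},
$O_1(\la^m)O_2(\la^{m'})=O_3(\la^{m+m'})$. For $\la\les1$, an $O_1$ term is also
$O_2$ and $O_3$. The H\"older bounds on $\tau$ and $v$ give
\begin{equation}\label{mod}
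|\tau(\alpha)-\tau(\alpha')|\les\eps_\la\jb{\la(\alpha-\alpha')},\qquad
|v(\alpha)-v(\alpha')|\les\la^{\frac12}\eps_\la\jb{\la(\alpha-\alpha')}^{\frac12}.
\end{equation}
Thus $\tau\lo$ may be replaced by $\tau$, and either may be commuted with a smooth
multiplier at frequency $\la$, with a relative error $O(\eps_\la)$ in $L^2$ and in
$L^\infty$. We call this \emph{freezing}. Since
$\tau(\alpha)\cdot\tau(\alpha')=1-\frac12|\tau(\alpha)-\tau(\alpha')|^2$, we also have
\begin{equation}\label{unit}
\tau\cdot\tau\lo=1+O(\eps_\la^2),\qquad
n\cdot\pa^jn\lo=\tau\cdot\pa^j\tau\lo=O(\la^j\eps_\la^2)\quad(j\ge1).
\end{equation}

\subsection{Bilinear multipliers}
Let $m(\xi_1,\xi_2)$ be supported in $|\xi_1|\sim\nu$, $|\xi_2|\sim\mu$,
$|\xi_1+\xi_2|\sim\la$, and let $m(f_1,f_2)$ be the associated operator. Let
$\la_-$ and $\la_+$ be the least and the greatest of $\la,\nu,\mu$. Among
$\xi_1,\xi_2,\xi_1+\xi_2$, choose as coordinates the one $\xi'$ attached to $\la_-$
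and another one $\xi''$. We write $m\in S(C)$ if
$|\pa_{\xi'}^j\pa_{\xi''}^lm|\les_{j,l}C\la_-^{-j}\la_+^{-l}$ for all $j,l$.
Fourier inversion then gives
\begin{equation}\label{kernel}
\int m(f_1,f_2)f_3\,d\alpha=
\iiint k(y',y'')f_{j_1}(\alpha-y')f_{j_2}(\alpha-y'')f_{j_3}(\alpha)\,dy'dy''d\alpha .
\end{equation}
Here $f_{j_1}$ is the factor attached to $\la_-$, $f_{j_2}$ and $f_{j_3}$ are the
other two, and $\iint|k|\jb{\la_-y'}^l\jb{\la_+y''}^l\les_lC$ for all $l$. In
particular $\nm{m(f_1,f_2)}_2\les C\nm{f_1}_\infty\nm{f_2}_2$.

\begin{lemm}\label{l:res}
For signs $\iota,\iota'$ put
$\Omega_{\iota\iota'}=\Lambda(\xi_1+\xi_2)-\iota\Lambda(\xi_1)-\iota'\Lambda(\xi_2)$.
If $m\in S(C)$, then $m/\Omega_{\iota\iota'}\in S(C\la_-^{-1}\la_+^{-1/2})$. If
moreover $\nu\le\la/K$ and $\iota'=-$, then $m/\Omega_{\iota\iota'}\in S(C\la^{-3/2})$.
\end{lemm}
\begin{proof}
The moduli of the three frequencies are of the form $x\le y$ and $x+y$, and
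$(x+y)^{3/2}-x^{3/2}-y^{3/2}\ge\frac12xy^{1/2}$. Hence
$|\Omega_{\iota\iota'}|\gtrsim\la_-\la_+^{1/2}$. This suffices if
$\la_-\approx\la_+$. Otherwise, suppose first that the two large frequencies enter
$\Omega_{\iota\iota'}$ with opposite signs. By the mean value theorem,
$\Omega_{\iota\iota'}$ then obeys the bounds of $S(\la_-\la_+^{1/2})$. If they enter
with the same sign, it has size $\la_+^{3/2}$ and obeys the bounds of $S(\la_+^{3/2})$.
\end{proof}

\section{Reduction to a dyadic system}\label{s:red}
\subsection{Almost holomorphic straightening}
Let $\chi\in C_0^\infty(-2,2)$ be real and equal to $1$ on $[-1,1]$. For
$-2y_0\le y<0$ define
\[
Z(\cdot,y)=\chi(yD)e^{-yD}z,\qquad Y=Z_y-iZ_\alpha=\rho(yD)\tau,\qquad
\rho(\xi)=-i\chi'(\xi)e^{-\xi}.
\]
Let $\nu$ be the dyadic number nearest to $1/|y|$. At frequency $\nu$ we have
$Y=O_1(1)$. By \eqref{mod}, $Z_\alpha=\tau+O(\eps_\nu)$ and $Z_y=n+O(\eps_\nu)$.
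Recall that $\RE\tau\gtrsim1$, and note that
$\pa_y(\IM Z-\eta(\RE Z))=1/\cos\theta+O(|y|^{1/2})$. So, for small $y_0\approx1$,
the map $Z$ is bi-Lipschitz from the strip into $\Omega$, and
$\operatorname{dist}(Z,\pa\Omega)\approx|y|$.

The function $f=\phi_x-i\phi_y$ is holomorphic in $\Omega$. Its trace, also written
$f$, is $\bar v$. Put $\Theta=f'\circ Z$.

\begin{lemm}\label{l:hol}
For $-y_0\le y<0$ we have
\begin{equation}\label{Theta}
\Theta=O(\nu^{\frac32}\eps_\nu),\qquad \tau\Theta=e^{y|D|}\pa P^-f+O(A^2).
\end{equation}
For $\la\ge2$ we have $P_\la^+f=O_2(\la^{1/2})$ and
\begin{equation}\label{Pplus}
P_\la^+f=\int_{-y_0}^0P_\la^+e^{yD}(Y\Theta)\,dy+O_3(\la^{\frac12}).
\end{equation}
\end{lemm}
\begin{proof}
On the curves $y=-y_0$ and $y=-2y_0$, the mean value property bounds $f\circ Z$ in
$L^2\cap L^\infty$ by $\nm f_{L^2(\Omega)}\les\nm\psi_{H^{1/2}}\les c_1$. Cauchy's
formula on the image of the strip therefore gives
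\[
\Theta(\alpha,y)=-\frac1{2\pi i}\int
\frac{(f(\alpha')-f(\alpha))\,\tau(\alpha')}{(z(\alpha')-Z(\alpha,y))^2}\,d\alpha'+O(1).
\]
The denominator has size $d^2$, where $d=|\alpha'-\alpha|+|y|$. So \eqref{mod} gives
the first bound in \eqref{Theta}. Next,
$z(\alpha')-Z=\tau(\alpha)(\alpha'-\alpha-iy)+O(Ad^{1+\gamma})$, whence
\[
\frac{\tau(\alpha)\tau(\alpha')}{(z(\alpha')-Z)^2}-\frac1{(\alpha'-\alpha-iy)^2}
=O\big(d^{-2}\min(1,Ad^\gamma)\big).
\]
The flat kernel produces $e^{y|D|}\pa P^-f$. The difference contributes $O(A^2)$,
because $|f(\alpha')-f(\alpha)|\les\min(1,Ad^{\gamma-1/2})$ and $2\gamma-\frac52>-1$.

By the chain rule, $(\pa_y+D)(f\circ Z)=Y\Theta$. We integrate this against
$P_\la^+e^{yD}$, whose norm on $L^2$ and $L^\infty$ is $O(e^{-\la|y|/4})$. The term
at $y=-y_0$ is $O(e^{-y_0\la/4}c_1)$ in both norms, which proves \eqref{Pplus}. The
$L^2$ norm of the integral is at most a constant times
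\[
\sum_\nu e^{-\la/(8\nu)}\nu^{\frac12}\eps_\nu c_\nu\les\la^{\frac12}\eps_\la c_\la .
\]
The $L^\infty$ bound is the same with $\eps$ in place of $c$.
\end{proof}

\subsection{The good unknowns}
For $\la\ge K$ define
\[
\zeta_\la=P_\la(n\lo\cdot z),\qquad u_\la=P_\la(\psi-v\lo\cdot z),\qquad
U_\la=|D|\zeta_\la+i|D|^{\frac12}u_\la .
\]
For $\la<K$ these functions are set equal to $0$. Let $\tilde b_\la=b_\la-\pa u_\la$.
We write $u=\sum u_\nu$, $u\lo=\sum_{\nu\le\max(1,\la/K)}u_\nu$ and $u\hi=u-u\lo$,
and likewise for $\zeta$ and $\tilde b$.

\begin{lemm}\label{l:first}
For $\la\ge2$ we have $U_\la=O_1(1)$, $b_\la=O_1(\la^{1/2})$, and
\begin{gather}
\theta_\la=\pa\zeta_\la+O_2(1),\qquad \tau_\la=n\pa\zeta_\la+O_2(1),\qquad
z_\la=n\zeta_\la+O_2(\la^{-1}),\label{f1}\\
v_\la=\tau\pa u_\la+n|D|u_\la+O_2(\la^{\frac12}),\label{f2}\\
\nm{\tilde b_\la}_\infty\les A^2\la^{-1-2\delta},\qquad
\nm{\tilde b_\la}_2\les\la^{\frac12}\eps_\la c_\la .\label{f3}
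\end{gather}
For $\la\ge K$ we have
\begin{equation}\label{f4}
P_\la^+(\tau\lo f)=2iP_\la^+(\zeta\,P^-\pa^2u)+O_3(\la^{\frac12}).
\end{equation}
\end{lemm}
\begin{proof}
We may assume $\la\ge K$. From $\pa\tau=n\pa\theta$ we get
\[
\pa\tau_\la=P_\la(n\lo\pa\theta)+\sum_{\nu>\la/K}P_\la(n_\nu\,\pa\theta_{\les\nu}).
\]
The sum is $O_2(\la)$ since $\pa\theta_{\les\nu}=O(\nu\eps_\nu)$. Freezing gives
$\tau_\la=n\theta_\la+O_2(1)$, then $z_\la=n\pa^{-1}\theta_\la+O_2(\la^{-1})$, and
then $\zeta_\la=\pa^{-1}\theta_\la+O_2(\la^{-1})$. This proves \eqref{f1}.

From $\pa\psi=v\cdot\tau$ and $\tau\lo f=\tau\lo\cdot v-i\,n\lo\cdot v$ we obtain
the exact identities
\begin{equation}\label{tn}
\begin{aligned}
P_\la(\tau\lo\cdot v)&=\pa u_\la-P_\la(v\hi\cdot\tau\hi)+P_\la(\pa v\lo\cdot z\hi),\\
P_\la(n\lo\cdot v)&=\mathsf HP_\la(\tau\lo\cdot v)-2\IM P_\la^+(\tau\lo f).
\end{aligned}
\end{equation}
The last term involves only $P_\mu^+f$ with $\mu\sim\la$, so it is $O_2(\la^{1/2})$
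by Lemma \ref{l:hol}. The two products in the first line are also $O_2(\la^{1/2})$.
Freezing gives \eqref{f2}, and $U_\la=O_1(1)$ follows.

In the same way $\pa b=\tau\cdot\pa v$ gives
\[
\pa b_\la=\pa^2u_\la+O_2(\la^{\frac32})
+\sum_{\nu>\la/K}P_\la(\tau_\nu\cdot\pa v_{\les\nu}).
\]
The term of index $\nu$ is $O(\nu^{3/2}\eps_\nu^2)$, and its $L^2$ norm is
$O(\nu^{3/2}\eps_\nu c_\nu)$. Summation proves \eqref{f3}. Bernstein's inequality
gives $\tilde b_\la=O(\eps_\la)$, hence $b_\la=O_1(\la^{1/2})$.

By \eqref{f2}, $f_\mu=2\bar\tau P^-\pa u_\mu+O_2(\mu^{1/2})$. We insert this in
\eqref{Theta}, freeze, and sum in $\mu$ using \eqref{sums}. We also apply \eqref{f1}
to $Y$, at the frequency $\nu\approx1/|y|$. The result is
\begin{equation}\label{Y}
\tau^2\Theta=2e^{y|D|}P^-\pa^2u+O(A^2),\qquad \bar\tau Y=i\rho(yD)\pa\zeta+O_2(1).
\end{equation}
Now multiply \eqref{Pplus} by $\tau\lo$, freeze, and write
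$\tau Y\Theta=(\bar\tau Y)(\tau^2\Theta)$. The errors in \eqref{Y} contribute
$\sum_\nu e^{-\la/(C\nu)}\nu^{-1}A^2c_\nu\les A^2\la^{-1}c_\la$ in $L^2$. Thus
\[
P_\la^+(\tau\lo f)=2i\int_{-y_0}^0P_\la^+e^{yD}
\big(\rho(yD)\pa\zeta\cdot e^{y|D|}P^-\pa^2u\big)\,dy+O_3(\la^{\frac12}),
\]
where the dot is the complex product. If $\xi_1$ is the frequency of $\zeta$, the
integral in $y$ equals
\begin{equation}\label{yint}
\int_{-y_0}^0e^{y\xi_1}\rho(y\xi_1)\,i\xi_1\,dy=1-\chi(-y_0\xi_1).
\end{equation}
Since $\xi_1$ is the largest of the three frequencies, the term containing $\chi$
involves only frequencies $\les1$ and is $O_3$. This proves \eqref{f4}.
\end{proof}

By summation, \eqref{f1}, \eqref{f2} and \eqref{f3} also hold for the parts of type
$\sharp$. For the parts of type $\flat$ we get
\begin{gather}
b\lo=\pa u\lo+\tilde b\lo,\qquad \pa\tilde b\lo=O(A^2),\qquad
\pa v\lo=\tau\pa^2u\lo+n\pa|D|u\lo+O(A^2),\label{low}\\
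(|D|\kappa)\lo=|D|\pa^2\zeta\lo+O(\la^2\eps_\la^2),\label{lowk}\\
\pa b\lo=O(\la^{\frac32}\eps_\la),\qquad
|S_\la b(\alpha)-S_\nu b(\alpha')|\les\nu^{\frac12}\eps_\nu\jb{\nu(\alpha-\alpha')}
\quad(\nu\les\la).\label{modb}
\end{gather}

\subsection{The Dirichlet--Neumann operator and the coefficient $a$}
Put $G_1(\zeta)r=-|D|(\zeta|D|r)-\pa(\zeta\pa r)$. If $\xi$ is the output frequency
and $\xi_2$ that of $r$, the symbol is $\xi\xi_2-|\xi||\xi_2|$. It vanishes unless
the frequency of $\zeta$ has modulus $|\xi|+|\xi_2|$.

\begin{lemm}\label{l:DN}
We have $\cN=|D|+G_1(\zeta)+\cN_2$, where
\[
\nm{\cN_2}_{L^2\to L^2}\les1,\qquad
\nm{\cN_2}_{H^{-1/4-\delta}\to H^{1/4+\delta}}\les A^2 .
\]
\end{lemm}
\begin{proof}
All these operators are symmetric in $L^2(d\alpha)$, so it is enough to bound
$(\cN_2r,r)$ for real $r$. Write $\eps(y)=\eps_\nu$ with $\nu\approx1/|y|$. By
\eqref{Y}, the Beltrami coefficient of $Z$ is
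\[
\mathfrak m=\frac{Z_\alpha+iZ_y}{Z_\alpha-iZ_y}
=-\frac12\rho(yD)\pa\zeta+O(\eps(y)^2)=O(\eps(y)).
\]
In the variables $(\alpha,y)$ the Dirichlet integrand is
\begin{equation}\label{dir}
|\nabla\varphi|^2-2\RE\big(\mathfrak m(\varphi_\alpha-i\varphi_y)^2\big)
+O(|\mathfrak m|^2|\nabla\varphi|^2).
\end{equation}
Take $\varphi_0=\chi(2y/y_0)e^{y|D|}r$, and put
$I=\iint\eps(y)^2|\nabla\varphi_0|^2+\nm r_{H^{-1}}^2$. By Plancherel's theorem,
$I\les\nm r_2^2$ and $I\les A^2\nm r^2_{H^{1/2-\gamma}}$.

Let $\phi_0$ be $\varphi_0\circ Z^{-1}$ extended by zero, and let $\phi_0-\phi_1$ be
the minimizer with trace $r$. By orthogonality,
\[
(\cN r,r)=\int_\Omega|\nabla\phi_0|^2-\int_\Omega|\nabla\phi_1|^2,\qquad
\int_\Omega|\nabla\phi_1|^2=\int_\Omega\nabla\phi_0\cdot\nabla\phi_1 .
\]
Write the last integral in the strip and integrate its flat part by parts. We have
$\nm{\Delta\varphi_0}_{L^2}\les\nm r_{H^{-1}}$, and $\phi_1$ vanishes on $\Sigma$. So
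Poincar\'e's inequality and \eqref{dir} give $\int|\nabla\phi_1|^2\les I$.

Finally we insert $\varphi_0$ in \eqref{dir}. Removing the cutoff costs
$O(\nm r^2_{H^{-1}})$, so that
\[
(\cN r,r)=(|D|r,r)+4\RE\int_{-y_0}^0\!\int
\rho(yD)\pa\zeta\,(e^{y|D|}P^-\pa r)^2\,d\alpha\,dy+O(I).
\]
By \eqref{yint} the middle term equals $4\RE\int\zeta(P^-\pa r)^2=(G_1(\zeta)r,r)$, up
to a term with bounded frequencies, which is $O(\nm r^2_{H^{-1}})$.
\end{proof}

\begin{lemm}\label{l:a}
We have $a=|D|\kappa+a_0$ and, for $\la\ge K$,
\[
\cD_\la v\lo=-\pa^2n\lo+n(|D|\kappa)\lo+R_\la,
\]
where $\nm{a_0}_{L^p+L^\infty}+\nm{R_\la}_{L^p+L^\infty}\les1$. Moreover
$\cD_\la v\lo=O(\la^2\eps_\la)$.
\end{lemm}
\begin{proof}
By Bernstein's inequality,
\begin{equation}\label{L2p}
\nm{\kappa_\nu}_{2p}+\nu\nm{U_\nu}_{2p}+\nu^{\frac12}\nm{v_\nu}_{2p}
+\nu^{-\frac12}\nm{\pa b_\nu}_{2p}\les\nu^{-\delta/2}.
\end{equation}
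We use \eqref{a} and the inclusion $L^2\subset L^p+L^\infty$. The functions $\kappa$
and $r_0$ are bounded in $L^2\cap L^{2p}$. This takes care of $\kappa^2$, of
$\cN_2r_0$, and of $G_1(\zeta)r_0=\sum_\nu G_1(\zeta_\nu)P_{\les\nu}r_0$. The terms
$g|D|\eta$ and $g\cos\theta$ are harmless. There remains
\[
v\cdot Dv-\tfrac12|D||v|^2=\frac1{2\pi}\int\frac{|v(\cdot+y)-v|^2}{y^2}\,dy
-2v\cdot|D|P^-v .
\]
The integral is bounded in $L^p$ by \eqref{L2p}. The last term is bounded in $L^2$,
since $\la\nm{P_\la^+f}_2\les\la^{-2\delta}$ by Lemma \ref{l:hol}.

By \eqref{euler},
\[
R_\la=-ig+S_\la(na_0)+[S_\la,n]\pa\mathsf H\kappa
-\sum_{\nu\le\la/K}[S_\la,b_\nu]\pa v-\sum_{\nu>\la/K}S_\la(b_\nu\pa v_{\les\nu}).
\]
An integration by parts in the kernel shows that
$\nm{[S_\la,f_1]\pa f_2}_p\les\nm{\pa f_1}_{2p}\nm{f_2}_{2p}$. This bounds the third
term. In the two sums we use this inequality for the pair $(b_\nu,v_\mu)$ when it
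occurs in a commutator with $\nu\le\mu$, and H\"older's inequality otherwise. The pair
contributes $\min(\nu,\mu)(\nu\mu)^{-\frac12-\frac\delta2}$ in $L^p$, which is summable.
The last assertion follows from Bernstein's inequality, since $\cD_\la v\lo$ has
spectrum in $|\xi|\le\la$.
\end{proof}

\subsection{The dyadic equations}
We write $U^+=U$ and $U^-=\bar U$.

\begin{defi}\label{d:adm}
Let $\Phi=(\Phi_\mu)$ be a family in which $\Phi_\mu$ has spectrum in the support of
$P_\mu$. An \emph{admissible sum} at frequency $\la\ge K$ is an expression
\[
Q_\la(\Phi)=\sum_{\nu,\mu\ge K}\ \sum_{\iota,\iota'=\pm}
m_{\la\nu\mu}^{\iota\iota'}(U_\nu^\iota,\Phi_\mu^{\iota'}),\qquad
m_{\la\nu\mu}^{\iota\iota'}\in
S\Big(\nu^{\frac12}\la_-\min\Big(\frac\la\mu,\frac\mu\la\Big)^{\frac14}\Big),
\]
with time independent symbols and uniform bounds.
\end{defi}

\begin{rema}\label{r:com}
For $\nu\les\la\approx\mu$ the condition is $m\in S(\nu^{3/2})$. Let $P$ be a smooth
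multiplier of size one at frequency $\la$. By \eqref{modb}, the operators
$[P,b\lo]\pa$ and $P\circ(\pa b\lo)$ have norm $O(\la^{3/2}\eps_\la)$ on $L^2$ and on
$L^\infty$. By \eqref{low}, they send $\Phi_\mu^\pm$, with $\mu\sim\la$, to an admissible
sum plus an error of $L^2$ norm $O(A^2\nm{\Phi_\mu}_2)$.
\end{rema}

\begin{prop}\label{p:red}
Let $\la\ge K$. Then $L_\la U_\la=O_2(\la^{3/2})$. Moreover the family
$\Phi_\la=\la^\sigma U_\la$ satisfies $L_\la\Phi_\la=Q_\la(\Phi)+F_\la$, where $Q_\la$
is admissible and
\begin{equation}\label{F}
\la^{-\sigma}F_\la=-i|D|^{\frac12}P_\la(R_\la\cdot z\hi)+O_3(\la^{\frac32}).
\end{equation}
\end{prop}
\begin{proof}
{\bf Step 1.} By \eqref{eqs}, $\cD_\la z=v-b\hi\tau$. Using $n\lo\cdot\tau\lo=0$, we find
\begin{align}
P_\la\cD_\la(n\lo\cdot z)&=P_\la\big[n\lo\cdot v-b\hi\,n\lo\cdot\tau\hi
+\cD_\la n\lo\cdot z\hi\big],\label{e1}\\
P_\la\cD_\la(\psi-v\lo\cdot z)&=P_\la\big[\kappa-g\eta+\tfrac12|v\hi|^2
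-b\hi\,v\hi\cdot\tau-\cD_\la v\lo\cdot z\hi\big].\label{e2}
\end{align}

{\bf Step 2.} Since $\pa_t\tau=\pa(v-b\tau)$,
\[
\cD_\la\tau\lo=\pa v\lo-\tau\lo\pa b\lo-\pa\big(S_\la(b\tau)-b\lo\tau\lo\big).
\]
If $k$ is the kernel of $S_\la$, then, as in \cite{CET},
\[
S_\la(b\tau)-b\lo\tau\lo=\int k(y)\,(b(\cdot-y)-b)(\tau(\cdot-y)-\tau)\,dy-b\hi\tau\hi
=O(\la^{\frac12}\eps_\la^2).
\]
This function has spectrum in $|\xi|\le\la$. Hence $\cD_\la n\lo=O(\la^{3/2}\eps_\la)$.
By \eqref{unit} and \eqref{low}, the linear terms cancel in the normal component:
\[
n\cdot\cD_\la n\lo=\tau\cdot\pa v\lo-\pa b\lo+O(A^2)=O(A^2).
\]
As $z\hi=n\zeta\hi+O_2(\la^{-1})$, the last term of \eqref{e1} is both
$O_2(\la^{1/2})$ and $O_3(\la^{1/2})$. By \eqref{tn}, the right side of \eqref{e1} is
therefore $|D|u_\la+O_2(\la^{1/2})$. More precisely, by Lemma \ref{l:first} and
\eqref{low} it equals
\begin{multline}\label{q1}
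|D|u_\la-P_\la(\pa u\hi\,\pa\zeta\hi)
-\mathsf HP_\la\big(|D|u\hi\,\pa\zeta\hi-\zeta\hi\,\pa|D|u\lo\big)\\
-4\RE P_\la^+(\zeta P^-\pa^2u)+O_3(\la^{\frac12}).
\end{multline}

{\bf Step 3.} From $\kappa=n\cdot\pa\tau$ we get
\[
\kappa_\la-\pa^2\zeta_\la=
P_\la\big[n\hi\cdot\pa\tau\hi-3\,\pa n\lo\cdot\tau\hi-\pa^2n\lo\cdot z\hi\big].
\]
Each product has $L^2$ norm $O(\la\eps_\la^2c_\la)$. For the last two this follows
from \eqref{f1} and \eqref{unit}. For the first, we use
$n\hi=-\tau\pa\zeta\hi+O_2(1)$ and $\nm{\pa\tau\hi}_2\les\la c_\la$, together with
$\nm{\tau\cdot\pa\tau\hi}_2\les\la\eps_\la c_\la$. The last bound holds because
$\pa\tau_\mu=n\pa^2\zeta_\mu+O_2(\mu)$. After projection, the three products are thus
$O_3(\la)$, and also $O_2(\la)$ by Bernstein's inequality. The same is true of
$g\eta_\la=O_1(\la^{-1})$.

By Lemma \ref{l:a}, the right side of \eqref{e2} is now $\pa^2\zeta_\la+O_2(\la)$. In its
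last term, write $z\hi=n\zeta\hi+O_2(\la^{-1})$ in the product with $n(|D|\kappa)\lo$.
Using Lemma \ref{l:first} and \eqref{lowk}, we see that this right side equals
\begin{equation}\label{q2}
\pa^2\zeta_\la+\tfrac12P_\la\big((|D|u\hi)^2-(\pa u\hi)^2\big)
-P_\la(\zeta\hi\,|D|\pa^2\zeta\lo)-P_\la(R_\la\cdot z\hi)+O_3(\la).
\end{equation}

{\bf Step 4.} Apply $|D|$ to \eqref{e1} and $i|D|^{1/2}$ to \eqref{e2}, and add. The
linear terms give $-i\Lambda U_\la$. For $\mu\sim\la$, changing $S_\la$ into $S_\mu$
shows that
\[
P_\mu(n\lo\cdot z)=\zeta_\mu+O_2(\la^{-1}),\qquad
P_\mu(\psi-v\lo\cdot z)=u_\mu+O_2(\la^{-\frac12}).
\]
So the commutators with $\cD_\la$, and the term $\frac12(\pa b\lo)U_\la$, are covered
by Remark \ref{r:com}. This proves the first assertion.

Express the quadratic terms of \eqref{q1} and \eqref{q2} through $U_\nu^\pm$ and
$U_\mu^\pm$, with $\nu\les\mu$. Either $\nu\les\la\approx\mu$ and the resulting symbol
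is in $S(\nu^{3/2})$, or $\nu\approx\mu\gtrsim\la$ and it is in $S(\la^{1/2}\nu)$. Passing
to $\Phi$ multiplies the symbol by $(\la/\mu)^\sigma$. As $\sigma>1$, the sum is admissible.
\end{proof}

\section{The semi-classical Strichartz estimate}\label{s:str}
With time norms taken on $[0,T]$, define
\[
\nm\Phi_{X_\la}=\nm\Phi_{L^\infty L^2}+\la^{-\beta}\nm\Phi_{L^qL^\infty},\qquad
\nm F_{X_\la'}=\inf_{F=F^1+F^2}\big(\nm{F^1}_{L^1L^2}+\la^\beta\nm{F^2}_{L^{q'}L^1}\big).
\]
For families, $X$ and $X'$ denote the $\ell^2$ sums of these norms.

\subsection{Wave packet parametrix}
\begin{theo}\label{t:str}
Assume $\int_0^TA^2dt\le1$. If $\la\ge K$ and $\Phi$ has spectrum in $|\xi|\sim\la$, then
\[
\nm\Phi_{X_\la}\les\nm{\Phi(0)}_2+\nm{L_\la\Phi}_{X_\la'} .
\]
\end{theo}
\begin{proof}
Let $\vartheta(\xi)$ be a smooth cutoff to $|\xi|\sim\la$, equal to $1$ on the spectra of
$\Phi$ and $L_\la\Phi$. We truncate $\Lambda$ smoothly outside a larger annulus, which
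does not change $L_\la\Phi$. Since $L_\la-\pa_t$ is skew-adjoint, the evolution is unitary.
By Duhamel's formula, duality and (A4), it suffices to prove
\begin{equation}\label{hom}
\nm{\vartheta(D)\Phi}_{L^qL^\infty}\les\la^\beta
\quad\text{whenever}\quad L_\la\Phi=0,\quad\nm\Phi_2=1 .
\end{equation}
In this proof $\xi$ lies near the support of $\vartheta$, and $O(C)$ denotes a function
whose $j$-th derivative in $\xi$ is bounded by $C_jC\la^{-j}$ for each $j\ge0$.

{\bf Step 1. The phase.} Write $\pa u_\nu=\omega_\nu^++\omega_\nu^-$, where
$\omega_\nu^+=(2i)^{-1}\pa|D|^{-1/2}U_\nu$ and $\omega_\nu^-=\overline{\omega_\nu^+}$.
By Lemma \ref{l:first}, Proposition \ref{p:red} and the boundedness of $b$,
\[
\nm{\omega_\nu^\pm}_\infty\les\nu^{-\delta},\qquad
\nm{(\pa_t\pm i\Lambda)\omega_\nu^\pm}_\infty\les\nu^{1-\delta}.
\]
Define
\[
\Psi(t,\alpha,\xi)=\sum_{\nu\le\la/K}\sum_\pm m_\pm(\xi,D)\omega_\nu^\pm,\qquad
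m_\pm(\xi,\xi_1)=-\frac{\xi+\xi_1/2}{\Lambda(\xi+\xi_1)-\Lambda(\xi)\mp\Lambda(\xi_1)} .
\]
For $|\xi_1|\sim\nu$, Lemma \ref{l:res} shows that $m_\pm$ is a symbol of size
$\la^{1/2}/\nu$. Hence
\begin{equation}\label{ph1}
\begin{gathered}
\Psi=O(\la^{\frac12}),\qquad \pa\Psi=O(\la^{\frac12}),\\
\pa_t\Psi+i\big(\Lambda(\xi+D)-\Lambda(\xi)\big)\Psi+(i\xi+\tfrac12\pa)\pa u\lo
=O(\la^{\frac12}).
\end{gathered}
\end{equation}
The multiplier acting on $\omega_\nu^+$ in $2\RE\Psi$ is
\[
m_+(\xi,\xi_1)+m_-(\xi,-\xi_1)=m_+(\xi,\xi_1)-m_+(\xi-\xi_1,\xi_1),
\]
a symbol of size $\la^{-1/2}$. Therefore $\RE\Psi=O(\la^{-1/2})$.

{\bf Step 2. Almost orthogonality.} Let $d=\jb{\la(\alpha-\alpha')}$. The function
\[
\Psi(\alpha)+\overline{\Psi(\alpha')}
=O\big(\la^{-\frac12}+\la^{\frac12}\min(1,|\alpha-\alpha'|)\big)
\]
has bounded real part, and it is both $O(d^{1/2})$ and $O(\la^{-1/2}d)$. Consider an
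integral in $\xi$ of $e^{i(\alpha-\alpha')\xi}e^{\Psi(\alpha)+\overline{\Psi(\alpha')}}O(1)$
over $|\xi|\sim\la$. Each integration by parts on the first exponential gains $d^{-1/2}$,
so the integral is bounded by $C\la d^{-2}$. By Schur's test, every amplitude
$e(\alpha,\xi)=O(1)$ supported in $|\xi|\sim\la$ satisfies
\begin{equation}\label{bessel}
\int\Big|\int e^{i\alpha\xi+\Psi}e(\alpha,\xi)\,\overline{f_0(\alpha)}\,d\alpha\Big|^2d\xi
\les\nm{f_0}_2^2,\qquad f_0\in L^2 .
\end{equation}
No regularity of $e$ in $\alpha$ is needed.

Fix a real $\chi_1\in C_0^\infty(-1,1)$ with $\nm{\chi_1}_2=1$, and set
\[
\chi^y(\alpha)=\chi_1(\la^{\frac12}(\alpha-y)),\qquad
\varphi_{y,\xi}=\la^{\frac14}\chi^ye^{i\alpha\xi+\Psi}.
\]
We have $\la^{1/2}\int\chi^y(\alpha)\chi^y(\alpha')\,dy=1+O(\la^{-1/2}d)$. The same
integrations by parts show that
\begin{equation}\label{repr}
\vartheta(D)\Phi=\frac1{2\pi}\iint(\Phi,\varphi_{y,\xi})\,\varphi_{y,\xi}\,
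\vartheta(\xi)\,dy\,d\xi+\mathcal R\Phi,
\end{equation}
where the kernel of $\mathcal R$ is bounded by $C\la^{1/2}d^{-2}$. In particular
$\nm{\mathcal R\Phi}_\infty\les1$.

{\bf Step 3. Propagation.} The kernel $k$ of the truncated $\Lambda$ has $L^1$ norm
$O(\la^{3/2})$ and decays rapidly at scale $1/\la$. In the integral
$\int k(y')e^{-iy'\xi}\chi^y(\alpha-y')e^{\Psi(\alpha-y')-\Psi(\alpha)}dy'$, expand the last
two factors to first order. Their increments are $O(\la^{1/2}|y'|)$, and we obtain
\[
e^{-\Psi}\Lambda(\xi+D)(\chi^ye^\Psi)=\Lambda(\xi)\chi^y-i\Lambda'(\xi)\pa\chi^y
+\chi^y\big(\Lambda(\xi+D)-\Lambda(\xi)\big)\Psi+O(\la^{\frac12}\varrho^y),
\]
where $\varrho^y=\jb{\la^{1/2}(\alpha-y)}^{-2}$. Now let the center move along
$y(t)=y+t\Lambda'(\xi)$. This cancels the term containing $\Lambda'$. The terms
$b\lo\pa\chi^y$ and $b\lo\chi^y\pa\Psi$ are $O(\la^{1/2}\varrho^y)$. In
$(i\xi b\lo+\frac12\pa b\lo)\chi^y$ we write $b\lo=\pa u\lo+\tilde b\lo$. The first part is
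cancelled by \eqref{ph1}. By \eqref{low}, the second part is
$i\xi\tilde b\lo(t,y(t))\chi^{y(t)}+O(\la^{1/2}A^2\varrho^{y(t)})$. Altogether,
\[
L_\la\varphi_{y(t),\xi}=i\big(\Lambda(\xi)+\xi\tilde b\lo(t,y(t))\big)\varphi_{y(t),\xi}
+\la^{\frac14}e^{i\alpha\xi+\Psi}O(\la^{\frac12}A^2\varrho^{y(t)}),
\]
where $\xi$-derivatives of the remainder are taken with the center fixed.

We have $\frac d{dt}(\Phi,\varphi_{y(t),\xi})=(\Phi,L_\la\varphi_{y(t),\xi})$. The first term
above does not change the modulus of this coefficient. By \eqref{bessel} applied to
$f_0=\varrho^y\Phi$, the second term contributes at most $C\la^{1/2}A^2$ in $L^2(dy\,d\xi)$.
Here we use that $(y,\xi)\mapsto(y(t),\xi)$ preserves measure.

Cut $[0,T]$ into $O(\la^{1/2})$ intervals $J$ with $\int_JA^2\le\la^{-1/2}$. On each of them,
\[
\Gamma(y,\xi)=\sup_{t\in J}|(\Phi,\varphi_{y(t),\xi})|
\quad\text{satisfies}\quad\nm{\vartheta\Gamma}_{L^2(dy\,d\xi)}\les1 .
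\]

{\bf Step 4. Counting packets.} Let $\alpha(t)$ be any measurable function. Let $E_t$ be the
set of $(y,\xi)$ with $|\xi|\sim\la$ and $|\alpha(t)-y-t\Lambda'(\xi)|\le\la^{-1/2}$. By
\eqref{repr},
\[
|\vartheta(D)\Phi(t,\alpha(t))|\les1+\la^{\frac14}\iint_{E_t}|\vartheta|\Gamma\,dy\,d\xi,
\qquad t\in J .
\]
Since $\Lambda''\approx\la^{-1/2}$, we have
$\la^{1/2}|E_t\cap E_{t'}|\les\min(\la,|t-t'|^{-1})$. This kernel has $L^{q/2}$ norm
$O(\la^{1-2/q})$. The $TT^*$ argument and Young's inequality give
$\nm{\vartheta(D)\Phi}_{L^q(J;L^\infty)}\les\la^{\frac12-\frac1q}$. Summing over $J$ yields
$\la^{\frac12-\frac1{2q}}=\la^\beta$, which is \eqref{hom}.
\end{proof}

\subsection{Removal of the quadratic terms}
\begin{theo}\label{t:nf}
Let $\Phi\in X$ be a family as in Definition \ref{d:adm} such that
\[
L_\la\Phi_\la=Q_\la(\Phi)+F_\la\quad(\la\ge K),\qquad \pa_t\Phi_\la=F_\la\quad(\la<K),
\]
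with admissible sums $Q_\la$. There is $\epsilon_*>0$, depending only on the implicit
constants, such that $\int_0^TA^2dt\le\epsilon_*$ implies
\[
\nm\Phi_X\les\nm{\Phi(0)}_{\ell^2L^2}+\nm F_{X'} .
\]
\end{theo}
\begin{proof}
Put
\[
d_\la=\sum_\mu\min\Big(\frac\la\mu,\frac\mu\la\Big)^{\frac18}\nm{\Phi_\mu}_2,\qquad
F_*=\sum_\mu\mu^{-\frac38}\nm{F_\mu}_2 .
\]
By Bernstein's inequality, $\nm{F_*}_{L^1_t}\les\nm F_{X'}$. We shall construct functions
$\cB_\la$ with spectrum in $|\xi|\sim\la$ such that
\begin{equation}\label{goal}
\nm{\cB_\la}_2\les\la^{-\frac12}d_\la,\qquad
\nm{L_\la\cB_\la-Q_\la}_2\les A^2d_\la+\la^{-\frac18}F_* .
\end{equation}

{\bf Step 1. Transport and bilinear multipliers.} Let $m\in S(1)$, and let $f_1,f_2$ have
frequencies $\nu,\mu\ge K$. We claim that
\begin{equation}\label{leib}
\nm{S_\la b\,\pa m(f_1,f_2)-m(S_\nu b\,\pa f_1,f_2)-m(f_1,S_\mu b\,\pa f_2)}_2
\les\la_+^{\frac32}\eps_{\la_+}\nm{f_1}_\infty\nm{f_2}_2 .
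\end{equation}
Pair the expression with a function $f_3$ of frequency $\la$, integrate the first term by
parts, and use \eqref{kernel}. Up to a term containing $\pa S_\la b$, we get three integrals
with the same sign, in each of which one factor is differentiated. By \eqref{modb}, the three
coefficients may all be replaced by $S_{\la_+}b(\alpha)$ with an admissible error. What remains
is the integral of $S_{\la_+}b$ against the derivative of the product. One more integration by
parts proves \eqref{leib}.

{\bf Step 2. A first normal form.} Let $Q_{\la\nu}$ be the part of $Q_\la$ which contains
$U_\nu^\pm$. Define $\cB_{\la\nu}$ by dividing each of its symbols by $i\Omega_{\iota\iota'}$.
Put $N=\max(\la,\nu)\approx\la_+$. Using Lemma \ref{l:res} and summing in $\mu$, we get
\begin{equation}\label{QB}
\nm{Q_{\la\nu}}_2\les\nu^{\frac12}\eps_\nu\min(\la,\nu)\,d_\la,\qquad
\nm{\cB_{\la\nu}}_2\les(\nu/N)^{\frac12}\eps_\nu d_\la .
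\end{equation}
In particular $\nm{L_\mu\Phi_\mu}_2\les\mu^{3/2}\eps_\mu d_\mu+\nm{F_\mu}_2$. For
$\tilde m=m/(i\Omega_{\iota\iota'})$ we have
\[
(\pa_t+i\Lambda)\tilde m(f_1,f_2)=m(f_1,f_2)+\tilde m\big((\pa_t+i\iota\Lambda)f_1,f_2\big)
+\tilde m\big(f_1,(\pa_t+i\iota'\Lambda)f_2\big).
\]
We combine this with \eqref{leib}, with the bound for $L_\mu\Phi_\mu$, and with
$L_\nu U_\nu=O(\nu^{3/2}\eps_\nu^2)$. This gives
\begin{equation}\label{crude}
\nm{L_\la\cB_{\la\nu}-Q_{\la\nu}}_2\les
\nu^{\frac12}\eps_\nu\,N\eps_N\,d_\la+\nu^{-\delta}\la^{-\frac18}F_* .
\end{equation}
If $\nu>\la/K$, the right side is at most a constant times
\begin{equation}\label{ok}
\nu^{-\delta}\big(A^2d_\la+\la^{-\frac18}F_*\big).
\end{equation}
The terms with $\nu\le\la/K$ and $\iota'=-$ also obey \eqref{ok}, because Lemma \ref{l:res}
provides an extra factor $\nu/\la$ for them.

{\bf Step 3. A second normal form.} There remain the terms $m(U,\Phi_\mu)$ with
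$U=U_\nu^\iota$, $\nu\le\la/K$ and $\mu\sim\la$. Write $f^y=f(\cdot-y)$. Then
\[
\tilde m(U,\Phi_\mu)=\iint k(y_1,y_2)\,U^{y_1}\Phi_\mu^{y_2}\,dy_1dy_2,\qquad
\iint|k|\jb{\nu y_1}^l\jb{\la y_2}^l\les_l(\nu/\la)^{\frac12}.
\]
In the rest of this step, constants may therefore grow polynomially in $\nu y_1$ and $\la y_2$.
With $y=y_2$ and $b_*=S_\la b-(S_\mu b)^y$, we have
\[
L_\la\Phi_\mu^y=(L_\mu\Phi_\mu)^y+b_*\pa\Phi_\mu^y+\tfrac12(\pa b_*)\Phi_\mu^y .
\]
Split $b=\pa u+\tilde b$ in $b_*$. For the low blocks of $\pa u$, the factor
$1-e^{-iy\xi_1}$ compensates for the derivative on $\Phi_\mu^y$, so these blocks produce an
admissible sum. The part $\tilde b$ is estimated by \eqref{f3} and \eqref{low}. Hence
\[
L_\la\Phi_\mu^y=Q_\la'(\Phi)+F',\qquad\nm{F'}_2\les A^2d_\la+\la^{\frac38}F_*,
\]
with an admissible sum $Q'_\la$ depending on $y$. Let $\cB'_{\la\nu'}$ be the corrections which
Step 2 associates with $Q_\la'$. We remove only those with $\nu'>\nu$, and set
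\[
\widetilde\Phi_y=\Phi_\mu^y-\sum_{\nu'>\nu}\cB'_{\la\nu'} .
\]
By \eqref{QB} and \eqref{crude},
\begin{equation}\label{tilde}
\begin{aligned}
\nm{\widetilde\Phi_y-\Phi_\mu^y}_2&\les(\nu/\la)^{\frac12}\eps_\nu d_\la,\\
\nm{L_\la\widetilde\Phi_y}_2&\les
\big(\nu^{\frac32}\eps_\nu+\la^{\frac12}+A^2\big)d_\la+\la^{\frac38}F_* .
\end{aligned}
\end{equation}
We replace the correction $\tilde m(U,\Phi_\mu)$ by
$\widetilde\cB=\iint k\,U^{y_1}\widetilde\Phi_{y_2}$. It still satisfies the second bound in
\eqref{QB}.

Let $\mathcal M_{y_1}=i[\Lambda,U^{y_1}]-i\iota(\Lambda U^{y_1})$. On functions of frequency
$\la$, this operator has $L^2$ norm $O(\la^{1/2}\nu\eps_\nu)$. Its symbol is $i\Omega_{\iota+}$,
so $\iint k\,\mathcal M_{y_1}\Phi_\mu^{y_2}=m(U,\Phi_\mu)$. Consequently
\[
L_\la\widetilde\cB-m(U,\Phi_\mu)=\iint k\Big[U^{y_1}L_\la\widetilde\Phi_{y_2}
+\mathcal M_{y_1}(\widetilde\Phi_{y_2}-\Phi_\mu^{y_2})
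+\widetilde\Phi_{y_2}(\cD_\la+i\iota\Lambda)U^{y_1}\Big].
\]
By Proposition \ref{p:red} and \eqref{modb},
$(\cD_\la+i\iota\Lambda)U^{y_1}=O(\nu^{3/2}\eps_\nu^2)$. With \eqref{tilde}, the last two terms
thus contribute $O(\nu^{3/2}\eps_\nu^2d_\la)$ in $L^2$. The first contributes
$(\nu/\la)^{1/2}\eps_\nu$ times the second bound in \eqref{tilde}. Since
$(\nu/\la)^{1/2}\eps_\nu\le\la^{-1/2}\nu^{-\delta}$, all of these are bounded by \eqref{ok}.
Summing the corrections over $\nu$ proves \eqref{goal}.

{\bf Step 4. Conclusion.} By Bernstein's inequality,
$\nm{\cB_\la}_{X_\la}\les\la^{-1/4}\nm{d_\la}_{L^\infty_t}$. Fix $\la_0\ge K$. For
$\la\ge\la_0$, apply Theorem \ref{t:str} to $\Phi_\la-\cB_\la$. For $K\le\la<\la_0$, apply it to
$\Phi_\la$, using $\nm{Q_\la}_2\les\la_0d_\la$. For $\la<K$, integrate the equation. As
$T\le\epsilon_*$, we obtain
\[
\nm\Phi_X\les\nm{\Phi(0)}_{\ell^2L^2}+\nm F_{X'}
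+\big(\la_0^{-\frac14}+\la_0\epsilon_*\big)\nm\Phi_X .
\]
We choose $\la_0$ large and then $\epsilon_*$ small.
\end{proof}

\section{Proof of Theorems \ref{t:apriori}, \ref{t:lin}, \ref{t:Cauchy}}\label{s:proof}
\subsection{The a priori estimate}
Let $\Phi_\la=\la^\sigma U_\la$.

{\bf Step 1.} By Lemma \ref{l:first} and the definition of $u_\la$, for $\la\ge K$ we have
\[
e_\la\les\nm{U_\la}_2+\la^{-\frac12}c_\la,\qquad
\nm{U_\la}_2\les\la^{\frac12}\nm{\psi_\la}_2+\sum_{\mu\sim\la}\nm{\tau_\mu}_2 .
\]
By \eqref{sums}, the term $\la^{-1/2}c_\la$ can be absorbed for large $\la$. For bounded $\la$,
(A2) gives $e_\la\les\nm{(\eta,\psi)}_{\cH^1}$, and we interpolate this norm between $L^2$ and
$\cH^s$. With \eqref{equiv} this yields
\begin{equation}\label{eqv}
\nm{\la^\sigma c_\la}_{\ell^2}\les\nm{(\eta,\psi)}_{\cH^s}\approx
\nm\Phi_{\ell^2L^2}+\nm{(\eta,\psi)}_2 .
\end{equation}
Also, \eqref{ww} and (A2) give $\nm{\pa_t(\eta,\psi)}_2\les\nm{(\eta,\psi)}_{\cH^s}$ in the
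variable $x$.

{\bf Step 2.} We estimate the source \eqref{F}. Cutting $R_\la$ at height $C\la^{1/4}$, we write
$R_\la=R^1+R^2$ with $\nm{R^1}_\infty\les\la^{1/4}$ and $\nm{R^2}_1\les\la^{-\delta/4}$. The
contribution of $R^1$ to \eqref{F} is $O_3(\la^{3/2})$. By \eqref{f1} and Bernstein's inequality,
\[
\la^{\sigma+\frac12}\nm{R^2\cdot z\hi}_1\les\la^{-\frac12-\frac\delta4}
\Big(\la^\sigma c_\la+\sum_{\mu>\la/K}(\la/\mu)^\sigma\nm{\Phi_\mu}_\infty\Big).
\]
Since $2\beta<\frac12+\frac\delta4$ and $\frac1{q'}-\frac1q=\frac\delta4$, we deduce that
\[
\nm F_{X'}\les\Big(\int_0^TA^2dt+T^{\frac\delta4}\Big)
\big(\nm\Phi_X+\nm{(\eta,\psi)}_{L^\infty\cH^s}\big).
\]
If $\int A^2$ is small, then so is $T$. In that case Theorem \ref{t:nf} and Step 1 give
\begin{equation}\label{tame}
\nm\Phi_X+\nm{(\eta,\psi)}_{L^\infty\cH^s}\les\nm{(\eta,\psi)(0)}_{\cH^s}.
\end{equation}
By subdivision into $O(1)$ intervals, \eqref{tame} holds for every $s\ge s_0$ as soon as
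$\int_0^TA^2\le1$.

{\bf Step 3.} Lemma \ref{l:first} gives $A\les1+\sum\la^\gamma\nm{U_\la}_\infty$. We have
$\gamma+\beta<1+2\delta$, so \eqref{tame} with $s=s_0$ gives $\nm A_{L^q_t}\les1$. Thus
\[
\int_0^TA^2dt\le1\quad\Longrightarrow\quad\int_0^TA^2dt\le CT^{\frac\delta4}.
\]
Choose $T_0$ with $CT_0^{\delta/4}<1$. By continuity in $T$, we have $\int_0^TA^2\le1$ whenever
$T\le T_0$. This bound and \eqref{tame} prove Theorem \ref{t:apriori}.\qed

\subsection{The linearized equation}
We take $\sigma=1+2\delta$ and work with \eqref{wr}. The quantity
$E=\nm w_{H^{1/4}}+\nm r_{H^{-1/4}}$ is equivalent to $\nm{(\dot\eta,\dot\psi)}_{\cH^{-1/4}}$. We
omit $f_1$ and $f_2$ from the formulas, since they only add $O(\nm{(f_1,f_2)}_{L^1\cH^{-1/4}})$ to
the $X'$ norm of the source. As $\int_0^TA^2\le1$, we may assume by subdivision that this
integral is small.

{\bf Step 1. New unknowns.} For each $\la$ put
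\[
\omega=|D|u\hi,\qquad \tilde r_\la=P_\la(r+\omega w),\qquad
\Phi_\la=|D|^{\frac14}w_\la+i|D|^{-\frac14}\tilde r_\la ,
\]
where the powers of $|D|$ are dropped for $\la=1$. Since $\omega$ is bounded,
$\nm\Phi_{\ell^2L^2}\approx E$. Let
\[
W=AE+\sum_\mu\mu^{-\frac\delta8}\nm{w_\mu}_\infty,\qquad\text{so that}\qquad
\nm W_{L^2_t}\les\big(\nm A_{L^2_t}+T^{\frac\delta8}\big)\nm\Phi_X .
\]
We have
\begin{equation}\label{ow}
\nm{\omega w}_2\le\nm\omega_2\nm{w_{\le\la}}_\infty+\nm\omega_\infty\nm{w_{>\la}}_2
\les\la^{-\frac12-\frac\delta2}W .
\end{equation}
Below, sums in $\nu$ run over $\nu>\max(1,\la/K)$. We write
$D_t\omega=(|D|\kappa)\hi+\sum\ell_\nu+a_1$, where
\[
\ell_\nu=\cD_\nu|D|u_\nu-|D|\kappa_\nu,\qquad a_1=\sum(b-S_\nu b)\,\pa|D|u_\nu .
\]
By \eqref{L2p}, $\nm{a_1}_p\les1$. The function $\ell_\nu$ has spectrum in $|\xi|\sim\nu$. By
Proposition \ref{p:red}, Remark \ref{r:com} and \eqref{f1}, it is $O_2(\nu^2)$.

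From \eqref{wr} and Lemmas \ref{l:DN} and \ref{l:a} we obtain the exact equations
\begin{equation}\label{lw}
P_\la(\cD_\la w+w\pa b\lo)-|D|\tilde r_\la=
P_\la\big[G_1(w)u\hi+G_1(\zeta)r\big]+P_\la\big[\cN_2r-\pa(\tilde b\hi w)\big]
\end{equation}
and
\begin{equation}\label{lr}
\begin{aligned}
P_\la\cD_\la(r+\omega w)-\pa^2w_\la={}&
P_\la\big[|D|u\hi\,|D|r-\pa u\hi\,\pa r-w(|D|\kappa)\lo\big]\\
&+P_\la\big[\omega\cN_2r-\pa(b\hi\omega w)-\omega w\,\pa b\lo\big]\\
&+P_\la\Big[w\sum\ell_\nu-\tilde b\hi\pa r+\omega\,G_1(\zeta)r\Big]
+P_\la\big[(a_1-a_0)w\big].
\end{aligned}
\end{equation}
We call a term of \eqref{lw} \emph{negligible} if its $L^2$ norm is
$O(\la^{-\frac14-\frac\delta2}AW)$. We call a term of \eqref{lr} negligible if it is the sum of a
function with $L^2$ norm $O(\la^{\frac14-\frac\delta2}AW)$ and a function with $L^1$ norm
$O(\la^{-\frac\delta8}W)$. In the equation for $\Phi$, negligible terms have $X'$ norm
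$O(\nm W_{L^2_t})$.

{\bf Step 2. Negligible terms.} We show that all the brackets, except the first one in each
equation, are negligible. The terms containing $\cN_2$ are covered by Lemma \ref{l:DN}. By
\eqref{f3}, $\nm{\tilde b_\nu}_2\les A\nu^{-\frac54-2\delta}$, so that
\[
\nm{P_\la\pa(\tilde b\hi w)}_2\les\la\sum\nm{\tilde b_\nu}_2\nm{w_{\les\nu}}_\infty
\les\la^{-\frac14-\delta}AW .
\]
The other two terms in the second line of \eqref{lr} have $L^2$ norm
$O(\la^{3/2}\eps_\la\nm{\omega w}_2)$, and \eqref{ow} applies.

The three terms in the next bracket have the form $\sum P_\la(f_\nu k)$, where $f_\nu$ has spectrum
in $|\xi|\sim\nu$. For $\nu\les\la$ we estimate the summand in $L^2$, and only $k_{\les\la}$ matters.
For $\nu\gg\la$ we estimate it in $L^1$ by $\nm{f_\nu}_2\nm{k_{\sim\nu}}_2$. The required bounds are
as follows.
\begin{itemize}
\item For $f_\nu=\ell_\nu$ and $k=w$:
\[
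\nm{f_\nu}_2\les A\nu^{\frac14-2\delta},\qquad \nm{k_{\les\la}}_\infty\les\la^{\frac\delta8}W,
\qquad \nm{k_\mu}_2\les\mu^{-\frac14}E .
\]
\item For $f_\nu=\tilde b_\nu$ and $k=\pa r$:
\[
\nm{f_\nu}_\infty\les A^2\nu^{-1-2\delta},\qquad \nm{f_\nu}_2\les A\nu^{-\frac54-2\delta},
\qquad \nm{k_\mu}_2\les\mu^{\frac54}E .
\]
\item For $f_\nu=|D|u_\nu$ and $k=G_1(\zeta)r$:
\[
\nm{f_\nu}_\infty\les A\nu^{-\frac14-\delta},\qquad \nm{f_\nu}_2\les\nu^{-\frac12-\delta},\qquad
\nm{k_\mu}_2\les\mu\sum_{\nu'\gtrsim\mu}\nu'^{\frac14}\eps_{\nu'}E\les A\mu^{\frac12-\delta}E .
\]
\end{itemize}
In each case we get $O(\la^{\frac14-\delta}AW)$ in $L^2$ and $O(\nu^{-2\delta}AE)$ in $L^1$.

Finally, in the product $(a_1-a_0)w_\mu$ we cut $a_1-a_0$ at height $C(\la\mu)^{1/8}$. The bounded
part gives $O((\la/\mu)^{1/8}E)$ in $L^2$. The other part gives
$O((\la\mu)^{-\delta/8}\nm{w_\mu}_\infty)$ in $L^1$. The sum over $\mu$ is negligible.

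{\bf Step 3. Quadratic terms.} By \eqref{lowk}, we may replace $(|D|\kappa)\lo$ by
$|D|\pa^2\zeta\lo$ up to a negligible term. Replace also $r$ by $\sum\tilde r_\mu$ for the moment.
In the equation for $\Phi_\la$, the first brackets then consist of terms
$m(U_\nu^\pm,\Phi_\mu^\pm)$ of the following kinds:
\[
\begin{array}{l|l|l}
\text{term}&\text{frequencies}&\text{symbol class}\\\hline
G_1(w)u\hi&\mu\approx\nu\gtrsim\la&S\big(\nu^{1/2}\la(\la/\mu)^{1/4}\big)\\
G_1(\zeta)r&\nu\approx\max(\la,\mu)&S\big((\la\mu)^{5/4}\nu^{-1}\big)\\
|D|u\hi|D|r-\pa u\hi\pa r&\nu\approx\la\gtrsim\mu&S\big(\nu^{1/2}\mu(\mu/\la)^{1/4}\big)\\
w\,|D|\pa^2\zeta\lo&\nu\le\la/K,\ \mu\sim\la&S\big(\nu^2\la^{-1/2}\big)
\end{array}
\]
The first two restrictions on the frequencies come from the symbol of $G_1$. The third holds
because $|\xi_1||\xi_2|+\xi_1\xi_2$ vanishes when the signs of $\xi_1,\xi_2$ differ. All four kinds
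are admissible when $\la,\mu\ge K$. If $\la<K$ or $\mu<K$, H\"older's inequality gives the bound
$A\nu^{-1/4}E$ with $\nu\gtrsim\la$, and these terms are negligible.

By \eqref{ow}, the error made in replacing $r$ amounts to evaluating the same sums on a family
$\Phi'$ with $\nm{\Phi_\mu'}_2\les\mu^{-3/4}W$. Its $L^2$ norm is at most a constant times
\[
AW\sum_{\nu,\mu}\nu^{-\frac14-\delta}\la_-\,\mu^{-\frac34}\les\la^{-\delta}AW,
\]
the sum being over the pairs which contribute to the frequency $\la$. So this error is negligible.

The commutators with $\cD_\la$ and the terms containing $\pa b\lo$ are treated by Remark
\ref{r:com} and \eqref{ow}. They give admissible sums, negligible terms, and errors of size
$A^2\sum_{\mu\sim\la}\nm{\Phi_\mu}_2$. For $\la<K$, the linear and transport terms are simply $O(E)$
in $L^2$.

Thus $\Phi$ satisfies the hypotheses of Theorem \ref{t:nf}, with
\[
\nm F_{X'}\les\nm{(f_1,f_2)}_{L^1\cH^{-1/4}}+\big(\nm A_{L^2_t}+T^{\frac\delta8}\big)\nm\Phi_X .
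\]
The last term is absorbed, and Theorem \ref{t:lin} follows.\qed

\subsection{The Cauchy problem}\label{ss:Cauchy}
Fix $s_0\in(\frac32,s)$ and write $\Xi=(\eta,\psi)$.

{\bf Step 1. Smooth data.} Let $\Xi(0)\in\mathcal U^s(R,h)$ be smooth, and let $\Xi$ be the
solution given by (A1). Suppose that \eqref{hyp} holds on $[0,t]$ with $M=R+1$ and depth $h/2$, where
$t\le T_0$. Theorem \ref{t:apriori} then bounds $\Xi$ in $\cH^s$, and hence $\pa_t\Xi$ in $L^2$. By
interpolation, $\nm{\Xi(t)-\Xi(0)}_{\cH^{s_0}}\le Ct^c$ for some $c>0$. A continuity argument
shows that \eqref{hyp} persists, with depth $3h/4$, up to a time $T$ which depends only on
$s,R,h,g$. All higher norms remain bounded by Theorem \ref{t:apriori}. By (A1), the solution exists
on $[0,T]$.

{\bf Step 2. Differences.} Consider the segment joining two smooth data in $\mathcal U^s(R,h)$. The
solutions issued from it are uniformly bounded in every Sobolev space. By (A2) and (A3), the
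difference $\dot\Xi$ of two of them solves \eqref{lin} with a source whose $\cH^{-1/4}$ norm is at most
$C'\nm{\dot\Xi}_{\cH^{10}}^2\le C''\nm{\dot\Xi}_{\cH^{-1/4}}^{3/2}$. Here $C''$ depends on the segment.
Theorem \ref{t:lin} and a continuity argument give
\begin{equation}\label{lip}
\nm{\dot\Xi}_{L^\infty\cH^{-1/4}}\le2C\nm{\dot\Xi(0)}_{\cH^{-1/4}}
\end{equation}
whenever the two data are close enough on the segment. The constant $C$ does not depend on the
segment. By subdivision, \eqref{lip} therefore holds for its endpoints.

{\bf Step 3. Existence and continuity.} We use frequency envelopes, as in \cite{Tao,Primer}. For
$\Xi_0\in\mathcal U^s(R,h)$ put
\[
\mathfrak c_\la=\sum_\mu\min(\la/\mu,\mu/\la)\nm{P_\mu\Xi_0}_{\cH^s}\in\ell^2 .
\]
For $\la\ge\la_1(s,R,h)$, the datum $P_{\le\la}\Xi_0$ lies in $\mathcal U^s(R,3h/4)$. Let $\Xi^\la$ be
the corresponding solution from Step 1. It has depth $h/2$. By Theorem \ref{t:apriori} and \eqref{lip},
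\[
\nm{\Xi^\la}_{L^\infty\cH^{s+1}}\les\la\,\mathfrak c_\la,\qquad
\nm{\Xi^{2\la}-\Xi^\la}_{L^\infty\cH^{-1/4}}\les\la^{-s-\frac14}\mathfrak c_\la .
\]
Hence $\nm{P_\mu(\Xi^{2\la}-\Xi^\la)}_{L^\infty\cH^s}\les\min(\la/\mu,\mu/\la)\,\mathfrak c_\la$. It
follows that $\Xi^\la$ converges in $C^0([0,T];\cH^s)$ to a limit $\Xi$, with
\[
\nm{\Xi-\Xi^\la}^2_{L^\infty\cH^s}\les\sum_{\mu\ge\la}\mathfrak c_\mu^2 .
\]
By (A2) the limit solves \eqref{ww}, and \eqref{lip} passes to the limit. The convergence is uniform
on compact sets of data. For fixed $\la$, the map $\Xi_0\mapsto\Xi^\la$ is continuous, by
\eqref{lip} and interpolation. This proves parts 1 and 3. We write $\Xi(t)=\mathcal S_t\Xi_0$. By
continuity, $\mathcal S_t$ inherits the local semigroup property from smooth solutions.

{\bf Step 4. Uniqueness.} Let $\Xi\in L^\infty([0,T];\cH^s)$ be any solution with depth bounded from
below. By the equation, $\Xi$ is Lipschitz in time with values in $L^2$. It is therefore continuous
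in $\cH^{s_0}$, and all its values lie in some $\mathcal U^s(R',h')$. By (A2) and interpolation,
$\mathcal X(\Xi)$ is continuous in $\cH^{-1/4}$. So $\Xi$ is $C^1$ with values in this space. The same
holds for the solutions of Step 3. Consequently, for each $t'$,
\[
\nm{\Xi(t'+\epsilon)-\mathcal S_\epsilon\Xi(t')}_{\cH^{-1/4}}=o(\epsilon)
\qquad(\epsilon\to0^+).
\]
Fix $t>0$, small in terms of $R'$ and $h'$. By \eqref{lip} and the semigroup property, the map
$t'\mapsto\mathcal S_{t-t'}\Xi(t')$ is continuous from $[0,t]$ to $\cH^{-1/4}$, and its right
derivative vanishes everywhere. It is thus constant, which means that $\Xi(t)=\mathcal S_t\Xi(0)$.
Iterating, we see that two such solutions with the same datum agree on $[0,T]$. This completes the
proof of Theorem \ref{t:Cauchy}.\qed

\appendix
\section{Appendix: Quoted results}
In (A1)--(A3) the surfaces have positive depth, and constants depend on a lower bound for it.

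\medskip\noindent
{\bf (A1)} (\cite[Theorem 1.1]{ABZ1} and the blow-up criterion \cite[Theorem 1.3]{PN1}.) A datum in
$\bigcap_s\cH^s$ gives rise to a unique maximal smooth solution of \eqref{ww}. This solution can be
continued as long as its $\cH^3$ norm stays bounded and its depth stays bounded from below.

\medskip\noindent
{\bf (A2)} (\cite[Section 3, in particular Theorem 3.12]{ABZ3}.) For $s>1$ and
$\frac12\le m\le s+\frac12$ there is a nondecreasing function $\mathcal F$ such that
\begin{gather*}
\nm{G(\eta)f}_{H^{m-1}}\le\mathcal F(\nm\eta_{H^{s+1/2}})\nm f_{H^m},\\
\nm{(G(\eta_1)-G(\eta_2))f}_{H^{-1/2}}\le
\mathcal F(\nm{(\eta_1,\eta_2)}_{W^{1,\infty}})\nm{\eta_1-\eta_2}_{W^{1,\infty}}\nm f_{H^{1/2}} .
\end{gather*}

\noindent
{\bf (A3)} (\cite[Proposition 2.11]{ABZ1}, after \cite{La}.) Let $s>\frac52$ and $\psi\in H^s$. The map
$\eta\mapsto G(\eta)\psi$ is differentiable from $H^{s+1/2}$ to $H^{s-1}$, with differential
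$\dot\eta\mapsto-G(\eta)(B\dot\eta)-\pa_x(V\dot\eta)$.

\medskip\noindent
{\bf (A4)} (\cite{CK}.) Let $E_1,E_2$ be Banach spaces and $1\le p_1<p_2\le\infty$. If
$F\mapsto\int k(t,t')F(t')\,dt'$ is bounded from $L^{p_1}(E_1)$ to $L^{p_2}(E_2)$, then so is its
restriction to $t'<t$, with a norm larger by at most a factor $C(p_1,p_2)$.

\end{document}
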